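# Continuity of the phase transition in the classical Heisenberg and XY models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the phase transition of the nearest-neighbour classical Heisenberg ferromagnet on $\mathbb Z^d$ is continuous in every dimension $d\ge3$. The spontaneous magnetization and the energy are continuous at every temperature, and the magnetization vanishes at the critical point. We also determine all translation-invariant Gibbs measures at every temperature: they are the mixtures of the rotations of one ergodic measure. The same results hold for the XY and $O(4)$ models. The proof does not need Griffiths' second inequality for three or four components. It rests on an entropy argument showing that the Gibbs measures, seen through the angle between each spin and a fixed subspace, are totally ordered.

## 1. Introduction

Kirkpatrick and Meckes [KM] analysed the classical Heisenberg model on the complete graph, as a guide to the lattice model. They found a continuous transition from a single disordered macrostate to a sphere of ordered ones. We prove that the macrostates on $\mathbb Z^d$ have the same structure and that the transition is continuous. This includes the physical case $d=3$.

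### 1.1 The model

Let $J:\mathbb Z^d\to[0,\infty)$ be even, with $J(0)=0$ and $\|J\|:=\sum_xJ(x)<\infty$. Assume that its support generates $\mathbb Z^d$ and has more than two elements. The last condition excludes only the nearest-neighbour chain. Put $J_{xy}=J(y-x)$, and call $\{x,y\}$ an *edge* if $J_{xy}>0$. The main example is the nearest-neighbour model, $J(x)=\mathbf 1_{|x|=1}$.

Fix $N\ge2$ and $\beta>0$. A probability measure on $(\mathbb S^{N-1})^{\mathbb Z^d}$ is a *Gibbs measure* if, for each finite $\Lambda$, the conditional law of $\sigma_\Lambda$ given $\sigma_{\Lambda^c}$ has density proportional to
$$\exp\Big(\beta\sum_{\{x,y\}\cap\Lambda\ne\emptyset}J_{xy}\,\sigma_x\cdot\sigma_y\Big)$$
with respect to the uniform measure. The cases $N=2$ and $N=3$ are the XY and Heisenberg models.

Let $\mathcal G_\beta$ be the set of translation-invariant Gibbs measures. For $R\in O(N)$, let $R\mu$ be the image of $\mu$ under $(\sigma_x)\mapsto(R\sigma_x)$. With $\Lambda_L=\{-L,\dots,L\}^d$, the pressure is
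$$p(\beta,h)=\lim_{L\to\infty}\frac1{|\Lambda_L|}\log\int\exp\Big(\beta\sum_{\{x,y\}\subset\Lambda_L}J_{xy}\,\sigma_x\cdot\sigma_y+h\sum_{x\in\Lambda_L}\sigma_x^1\Big)d\sigma .$$
The spontaneous magnetization $m^*(\beta)$ is the right derivative of $p(\beta,h)$ in $h$ at $h=0$.

### 1.2 Results

**Theorem 1 (Gibbs measures; no latent heat).** *Let $N\in\{2,3,4\}$, let $d$ and $J$ be as above, and let $\beta>0$.*

1. *For each $v\in\mathbb S^{N-1}$ there is exactly one $\mu_\beta^v\in\mathcal G_\beta$ with $\mu^v_\beta(\sigma_0)=m^*(\beta)v$. It is ergodic, and $R\mu_\beta^v=\mu_\beta^{Rv}$.*
2. *Every element of $\mathcal G_\beta$ is a mixture of the $\mu_\beta^v$. In particular, $\mathcal G_\beta$ is a single point if $m^*(\beta)=0$.*
3. *The function $\beta\mapsto p(\beta,0)$ is continuously differentiable on $(0,\infty)$.*

Let $\langle\cdot\rangle_{L,\beta}$ be the model on the torus $\mathbb Z^d/L\mathbb Z^d$ with periodized couplings, regarded as a measure on periodic configurations. The next two theorems use the infrared bound in the following form.

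**(IR)** There are $C<\infty$ and $0<\alpha<d$ such that, for all $\beta>0$, all even $L$ and all nonzero $q\in\frac{2\pi}L\mathbb Z^d\cap(-\pi,\pi]^d$,
$$\widehat G_L(q):=\sum_{x\in\mathbb Z^d/L\mathbb Z^d}e^{iq\cdot x}\langle\sigma_0\cdot\sigma_x\rangle_{L,\beta}\le C\beta^{-1}|q|^{-\alpha}.$$

By Fröhlich, Simon and Spencer [FSS], (IR) holds with $\alpha=2$ for the nearest-neighbour model in every $d\ge3$. It also holds for the reflection-positive couplings $J(x)=|x|_1^{-d-s}$, $s>0$, when $\min(s,2)<d$ [FILS].

**Theorem 2 (continuity of the transition).** *Let $N\in\{2,3,4\}$. Consider the nearest-neighbour model in dimension $d\ge3$, or any $J$ satisfying (IR). Then $m^*$ is continuous on $(0,\infty)$. In particular, at $\beta_c:=\inf\{\beta:m^*(\beta)>0\}\in(0,\infty)$,*
$$m^*(\beta_c)=0 .$$
*There is a unique translation-invariant Gibbs measure at $\beta_c$, and its two-point function tends to zero at infinity.*

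Let $(T_x\sigma)_y=\sigma_{x+y}$. On the torus, define the normalized total spin and the empirical field by
$$M_L=L^{-d}\sum_x\sigma_x,\qquad \mathcal E_L=L^{-d}\sum_x\delta_{T_x\sigma}.$$

**Theorem 3 (macrostates).** *Under the hypotheses of Theorem 2, fix any $\beta>0$ and let $\Theta$ be uniform on $\mathbb S^{N-1}$. As $L\to\infty$ through even integers, $\mathcal E_L$ converges in law to $\mu_\beta^\Theta$. In particular, $M_L$ converges in law to $m^*(\beta)\Theta$.*

This is the lattice counterpart of the description of the macrostates in [KM].

We do not obtain critical exponents or exponential decay of correlations below $\beta_c$. For $N=3,4$ we do not prove that $m^*$ is monotone in $\beta$; the theorems exclude a jump at every $\beta$ regardless. We also do not prove the theorems for $N\ge5$.

### 1.3 Previous results

*Ising model.* Continuity at $\beta_c$ is due to Yang [Y] for $d=2$, to Aizenman and Fernández [AF] for $d\ge4$, and to Aizenman, Duminil-Copin and Sidoravicius [ADS] for $d=3$. The translation-invariant Gibbs measures were classified by Lebowitz [L] outside a countable set of temperatures. Bodineau [B] and Raoufi [R] removed the exceptional set.

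*XY model.* Following [MMP, P], Fröhlich and Pfister [FP] obtained the classification in Theorem 1 at every $\beta$ where the pressure is differentiable, hence outside a countable set. That set could contain $\beta_c$. Maes and Shlosman [MS] conjectured that there are no exceptions. Continuity of the transition is described in the 2026 paper [X] as open in every dimension $d\ge3$.

*Heisenberg model.* Long-range order at low temperature in $d\ge3$ was proved in [FSS]. The mean-field approximation is asymptotically correct as $d\to\infty$ [KS, BC], but this does not exclude a small jump at fixed $d$. Garban and de Montgolfier [GM, Remark 4] recently described uniqueness of Gibbs states, even translation-invariant ones, as out of reach without Griffiths' second inequality. The recent results on exponential decay (see [E]) concern $d=2$. To my knowledge, for $N=3,4$ neither Theorem 1 nor Theorem 2 was known for the nearest-neighbour model in any dimension $d\ge3$.

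### 1.4 The method and its sources

Split $\mathbb R^N=V\oplus V^\perp$ into subspaces of dimension one or two. This is where $N\le4$ enters. Write
$$\sigma_x=\sin(u_x)\,s_x+\cos(u_x)\,t_x,$$
with unit vectors $s_x\in V$ and $t_x\in V^\perp$. Given the angles $u$, the fields $s$ and $t$ are Ising or XY ferromagnets. The proof has three steps.

1. The law of $u$ determines an ergodic Gibbs measure up to an orthogonal map (Section 3).
2. The laws of $u$ under ergodic Gibbs measures are totally ordered. Each is therefore determined by the single number $\mu(\sin^2u_0)$ (Section 4).
3. Every Gibbs measure can be rotated so that this number equals $\dim V/N$ (Section 5).

The splitting, and the FKG property of the angles, go back to [D, KPV, CC]. Section 2 uses Ginibre's method [Gi], and Lemma 5 is essentially due to Lebowitz, Messager–Miracle-Solé–Pfister and Pfister [L, MMP, P]. Lemma 9 is a continuous version of the coupling argument of Gozlan, Roberto, Samson and Tetali [GRST]; see also [F]. The idea of ordering free-energy minimizers through maxima and minima is inspired by Aubry–Mather theory and by Sheffield's cluster swapping [S]. The infrared bound plays a role similar to its role in [ADS].

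### 1.5 Standard facts

Let $\gamma_\Lambda$ be the model in $\Lambda$ with free boundary condition, let $\mu_\Lambda$ be the marginal of $\mu$ in $\Lambda$, and let $D(\cdot\|\cdot)$ be relative entropy. Put $|\partial\Lambda|=\sum_{x\in\Lambda,\,y\notin\Lambda}J_{xy}$, so that $|\partial\Lambda_L|=o(|\Lambda_L|)$. Every Gibbs measure satisfies
$$\mu_\Lambda\le e^{2\beta|\partial\Lambda|}\gamma_\Lambda .\tag{1}$$
We use the following facts [Ge, Chapters 4, 8 and 14–16].

* **(G1)** The set $\mathcal G_\beta$ is nonempty, and is a single point for small $\beta$. It contains all weak limit points of $\langle\cdot\rangle_{L,\beta}$ as $L\to\infty$. It also contains all weak limit points of sequences $\mu_j\in\mathcal G_{\beta_j}$ with $\beta_j\to\beta$.
* **(G2)** Every translation-invariant measure has a unique ergodic decomposition. For an element of $\mathcal G_\beta$, almost every component lies in $\mathcal G_\beta$.
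* **(G3)** (Variational principle.) A translation-invariant $\nu$ belongs to $\mathcal G_\beta$ if and only if $D(\nu_{\Lambda_L}\|\gamma_{\Lambda_L})=o(|\Lambda_L|)$.
* **(G4)** We have $m^*(\beta)=\max_{\mu\in\mathcal G_\beta}\mu(\sigma_0^1)$. The right and left derivatives of $p(\cdot,0)$ at $\beta$ are the maximum and minimum over $\mathcal G_\beta$ of $\frac12\sum_yJ_{0y}\,\mu(\sigma_0\cdot\sigma_y)$.

## 2. Inhomogeneous Ising and XY models

Let $k\in\{1,2\}$. Identify $\mathbb S^{k-1}$ with $\mathbb T_1=\{0,\pi\}$ or $\mathbb T_2=\mathbb R/2\pi\mathbb Z$, so that spins $s_x$ with angles $\theta_x$ satisfy $s_x\cdot s_y=\cos(\theta_x-\theta_y)$. Integrals over $\theta$ use normalized Haar measure.

For a finitely supported integer vector $n=(n_x)$, put $c_n(\theta)=\cos(n\cdot\theta)$. For an edge $e=\{x,y\}$, put $n_e=\mathbf 1_x-\mathbf 1_y$ (with either orientation) and $\chi_e=c_{n_e}=s_x\cdot s_y$. Given $a\in[0,1]^{\mathbb Z^d}$, we consider the ferromagnet with couplings
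$$K_e=\beta J_{xy}a_xa_y,\qquad e=\{x,y\}.$$

### 2.1 Ginibre positivity

Let $\Lambda$ be finite. Say that a continuous, $2\pi$-periodic function $\Phi(\theta,\theta')$ on $\mathbb R^\Lambda\times\mathbb R^\Lambda$ is of *positive type* if $\Phi(\varphi-\psi,\varphi+\psi)$ is a uniform limit of finite sums of terms $F(\varphi)F(\psi)$, with $F$ real, bounded and continuous. This class is closed under sums, products, nonnegative multiples, uniform limits and exponentiation. Every member satisfies
$$\iint_{\mathbb T_k^\Lambda\times\mathbb T_k^\Lambda}\Phi\,d\theta\,d\theta'\ge0.\tag{2}$$

To prove (2) for $k=2$, take $\varphi,\psi$ independent and uniform. For $k=1$, take $\zeta$ uniform on $\{0,\pi/2\}^\Lambda$, and then $\varphi,\psi$ conditionally independent and uniform on $\zeta+\{0,\pi\}^\Lambda$. In both cases $(\varphi-\psi,\varphi+\psi)$ is uniform on $\mathbb T_k^\Lambda\times\mathbb T_k^\Lambda$, and $\mathbb E[F(\varphi)F(\psi)]\ge0$.

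For all real $\tau$ and $\lambda$, the following identities exhibit functions of positive type:
$$\begin{aligned}
\cos(n\cdot\theta)+\cos(n\cdot\theta'-\tau)&=2\cos(n\cdot\varphi-\tau/2)\cos(n\cdot\psi-\tau/2),\\
c_n(\theta)-c_n(\theta')&=2\sin(n\cdot\varphi)\sin(n\cdot\psi),\\
\exp\big(\lambda c_n(\theta)c_n(\theta')\big)&=\exp\big(\tfrac\lambda2\cos(2n\cdot\varphi)\big)\exp\big(\tfrac\lambda2\cos(2n\cdot\psi)\big).
\end{aligned}\tag{3}$$
In particular we recover Ginibre's inequalities. If a measure has density proportional to the exponential of a nonnegative combination of the $c_n$, then $\langle c_n\rangle\ge0$ and all covariances $\langle c_n;c_{n'}\rangle$ are nonnegative.

### 2.2 Strict supermodularity at every distance

Define
$$Z^k_\Lambda(a)=\int_{\mathbb T_k^\Lambda}\exp\Big(\sum_{e\subset\Lambda}K_e\chi_e\Big)d\theta,\qquad \partial_x=\frac{\partial}{\partial a_x}.$$

**Lemma 4.** *For distinct $x,y\in\Lambda$, we have $\partial_x\partial_y\log Z_\Lambda^k\ge0$ on $[0,1]^\Lambda$. Moreover, for every $z\ne0$ there are a finite set $C_z\supset\{0,z\}$ and a constant $\kappa_z>0$, independent of $\Lambda$ and $a$, such that*
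$$\partial_x\partial_{x+z}\log Z_\Lambda^k(a)\ge\kappa_z\prod_{w\in x+C_z}a_w^2\qquad\text{whenever }x+C_z\subset\Lambda .$$

*Proof.* We have
$$\partial_x\partial_y\log Z^k_\Lambda=\sum_e(\partial_x\partial_yK_e)\langle\chi_e\rangle+\sum_{e\ni x,\ f\ni y}(\partial_xK_e)(\partial_yK_f)\langle\chi_e;\chi_f\rangle,\tag{4}$$
and every term is nonnegative. This proves the first assertion.

There is a simple cycle through $0$ and $z$. This is clear for nearest neighbours in $d\ge2$. In general, two neighbours $w,w'$ of $0$ with $w'\neq\pm w$ lie on the four-cycle $0,w,w+w',w'$. Opposite neighbours are both joined in this way to a third neighbour. So every edge lies on a cycle and there is no cut vertex, and Menger's theorem gives the claim.

Let $C_z$ be the vertex set of such a cycle, and let $\ell\ge3$ be its length. Let $\Gamma$ be the edge set of its translate by $x$, and put $C=x+C_z$. Choose distinct $e,f\in\Gamma$ with $x\in e$ and $x+z\in f$. Writing $\chi_g'=\chi_g(\theta')$, we have
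$$2(Z_\Lambda^k)^2\langle\chi_e;\chi_f\rangle=\iint(\chi_e-\chi_e')(\chi_f-\chi_f')\prod_{g\subset\Lambda}\exp\big(K_g(\chi_g+\chi_g')\big)\,d\theta\,d\theta'.$$
Expand the exponential for each edge $g$ meeting $C$. Keep only the linear term if $g\in\Gamma\setminus\{e,f\}$, and only the constant term otherwise. Everything discarded is of positive type. By (2), the right side is at least
$$(Z^k_{\Lambda\setminus C})^2\Big(\prod_{g\in\Gamma\setminus\{e,f\}}K_g\Big)\iint(\chi_e-\chi_e')(\chi_f-\chi_f')\prod_{g\in\Gamma\setminus\{e,f\}}(\chi_g+\chi_g')\,d\theta\,d\theta'.$$

Multiply out the last integrand. In a term with both primed and unprimed factors, some vertex meets exactly one unprimed edge. Shifting its unprimed angle by $\pi$ shows that the term integrates to zero. The two remaining terms each contribute $\int\prod_{g\in\Gamma}\chi_g\,d\theta$, which is $1$ for $k=1$ and $2^{1-\ell}$ for $k=2$. Also $Z^k_\Lambda\le \exp(\beta\|J\|\ell)Z^k_{\Lambda\setminus C}$. Hence
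$$\langle\chi_e;\chi_f\rangle\ge2^{1-\ell}\exp(-2\beta\|J\|\ell)\prod_{g\in\Gamma\setminus\{e,f\}}K_g .$$
Since $a\le1$, we have $\partial_xK_e\ge K_e$ and $\partial_{x+z}K_f\ge K_f$. Keep this one term in (4), and use $\prod_{g\in\Gamma}K_g=\prod_{g\in\Gamma}(\beta J_g)\prod_{w\in C}a_w^2$. ∎

### 2.3 The plus state

For $a\in(0,1]^{\mathbb Z^d}$, let $\mathcal Q(a)$ be the set of all Gibbs measures on $\mathbb T_k^{\mathbb Z^d}$ with couplings $K_e$. No translation invariance is assumed.

**Lemma 5.** *There is $\omega_a^+\in\mathcal Q(a)$, depending measurably and translation-covariantly on $a$, such that the following hold for every $\omega\in\mathcal Q(a)$.*

*(i) $\omega(c_n)\le\omega_a^+(c_n)$ for all $n$.*

*(ii) If $\omega(\chi_e)=\omega_a^+(\chi_e)$ for every edge $e$, then $\omega$ and $\omega_a^+$ have the same average under the global action of $O(k)$.*

*(iii) If in addition $k=1$ and $\omega_a^+(s_0)=0$, then $\omega$ is invariant under $s\mapsto-s$.*

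*Proof.* Let $\omega_\Lambda^\tau$ be the measure in $\Lambda$ with boundary angles $\tau$. By the first line of (3), the density of $\omega_\Lambda^0\otimes\omega_\Lambda^\tau$ is of positive type. So for $n$ and $e$ supported in $\Lambda$, and every real $\lambda$,
$$\iint\big(c_n(\theta)-c_n(\theta')\big)\exp\big(\lambda\chi_e(\theta)\chi_e(\theta')\big)\,\omega_\Lambda^0(d\theta)\,\omega_\Lambda^\tau(d\theta')\ge0.\tag{5}$$
Taking $\lambda=0$ and averaging over $\tau$ shows that $\omega^0_\Lambda(c_n)$ decreases as $\Lambda$ grows. Also $\omega_\Lambda^0(\sin(n\cdot\theta))=0$ by symmetry. Thus $\omega_\Lambda^0$ converges to a Gibbs measure $\omega_a^+$, independently of the exhaustion. This gives measurability and covariance.

Integrate (5) against $\omega(d\tau)$ and let $\Lambda\uparrow\mathbb Z^d$. We obtain (5) with $\omega_a^+\otimes\omega$ in place of $\omega_\Lambda^0\otimes\omega_\Lambda^\tau$. The case $\lambda=0$ is (i).

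Now assume the hypothesis of (ii), and let $\mathcal N=\{n:\omega(c_n)=\omega_a^+(c_n)\}$. For $n\in\mathcal N$, the infinite-volume version of (5) is a nonnegative function of $\lambda\in\mathbb R$ that vanishes at $0$. Its derivative there must vanish:
$$\omega_a^+(c_n\chi_e)\,\omega(\chi_e)=\omega_a^+(\chi_e)\,\omega(c_n\chi_e).$$
By Ginibre's inequalities, $\omega_a^+(\chi_e)$ is at least its value for the isolated edge $e$. That value is positive because $K_e>0$. Since $\omega(\chi_e)=\omega_a^+(\chi_e)$, we get $\omega_a^+(c_n\chi_e)=\omega(c_n\chi_e)$.

Now $2c_n\chi_e=c_{n+n_e}+c_{n-n_e}$, so (i) forces $n\pm n_e\in\mathcal N$. The graph is connected, so membership of $n$ in $\mathcal N$ depends only on $\sum_xn_x$.

As $0\in\mathcal N$, every $n$ with $\sum_x n_x=0$ lies in $\mathcal N$. The $O(k)$-average of any character is either zero or $c_n$ for such an $n$. (For $k=1$, note that $c_n$ depends only on $n$ modulo $2$.) This proves (ii).

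For (iii), let $\omega'$ be the spin flip of $\omega$. It also satisfies the hypothesis of (ii). Part (i), applied to both measures, gives $\omega(s_0)=\omega'(s_0)=0=\omega_a^+(s_0)$. So for both measures $\mathcal N$ contains every $n$ with sum $0$ or $1$. These give all characters, and therefore $\omega=\omega_a^+=\omega'$. ∎

## 3. The angles determine the state

Let $V\subsetneq\mathbb R^N$ have dimension $k\in\{1,2\}$, and put $k'=N-k$. Until Corollary 8, any $N\ge2$ is allowed. Write
$$\sigma_x=a_xs_x+b_xt_x,\qquad a_x=\sin u_x,\quad b_x=\cos u_x,\quad u_x\in[0,\pi/2],$$
where $s_x\in V$ and $t_x\in V^\perp$ are unit vectors. Under the uniform measure on the sphere, $u_x,s_x,t_x$ are independent, $s_x$ and $t_x$ are uniform, and $u_x$ has law
$$\rho(du)\propto\sin^{k-1}u\,\cos^{k'-1}u\,du .$$
Under any Gibbs measure, all $a_x$ and $b_x$ are almost surely positive. The interaction splits as
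$$\sigma_x\cdot\sigma_y=a_xa_y\,s_x\cdot s_y+b_xb_y\,t_x\cdot t_y.\tag{6}$$
Fix an orthonormal basis of $V$, which identifies its unit sphere with $\mathbb T_k$.

Let $\mu\in\mathcal G_\beta$, and let $\omega_{u,t}$ be the conditional law of $s$ given $(u,t)$. By (6), the law of $s_\Lambda$ given $(u,t,s_{\Lambda^c})$ is the finite-volume Gibbs measure with couplings $K_e$. Hence $\omega_{u,t}\in\mathcal Q(a)$ almost surely.

Define $\tilde\mu$ by sampling $(u,t)$ from $\mu$ and then sampling $s$ from $\omega_a^+$.

**Proposition 6.** *Almost surely, $\omega_{u,t}(\chi_e)=\omega_a^+(\chi_e)$ for every edge $e$. Consequently, $\omega_{u,t}$ and $\omega_a^+$ almost surely have the same $O(V)$-average.*

*Proof.* We first show that $\tilde\mu\in\mathcal G_\beta$. It is translation invariant because $\omega_a^+$ is covariant. Under $\tilde\mu$:

* the law of $(u,t)_\Lambda$ is at most $e^{2\beta|\partial\Lambda|}$ times its law under $\gamma_\Lambda$, by (1);
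* the law of $s_\Lambda$ given $(u,t)_\Lambda$ is a mixture of finite-volume measures whose boundary energies are bounded by $\beta|\partial\Lambda|$. It is therefore at most $e^{2\beta|\partial\Lambda|}$ times the corresponding conditional law under $\gamma_\Lambda$.

Thus $\tilde\mu_\Lambda\le e^{4\beta|\partial\Lambda|}\gamma_\Lambda$, and (G3) gives $\tilde\mu\in\mathcal G_\beta$.

Next let $\nu$ be any Gibbs measure. Given all other variables, including $s_0$ and $t_0$, the angle $u_0$ has law proportional to $\exp(A\sin u+B\cos u)\,\rho(du)$, where
$$A=\beta\sum_yJ_{0y}\,a_y\,s_0\cdot s_y,\qquad B=\beta\sum_yJ_{0y}\,b_y\,t_0\cdot t_y .$$
The function $\sin^ku\,\cos^{k'}u\,\exp(A\sin u+B\cos u)$ vanishes at $0$ and at $\pi/2$, so its derivative integrates to zero. This gives
$$\nu\big[a_0b_0^2A\big]=\nu\big[k'a_0^2-kb_0^2+a_0^2b_0B\big].\tag{7}$$
The right side depends only on the law of $(u,t)$, which is the same under $\mu$ and $\tilde\mu$. Subtracting the two instances of (7) yields
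$$\sum_yJ_{0y}\;\mu\Big[a_0b_0^2a_y\big(\omega_a^+(s_0\cdot s_y)-\omega_{u,t}(s_0\cdot s_y)\big)\Big]=0 .$$
Each integrand is nonnegative by Lemma 5(i), and $a_0b_0^2a_y>0$ almost surely. This proves the claimed equality for edges at $0$. Translation invariance gives it for all edges, and Lemma 5(ii) gives the last assertion. ∎

**Corollary 7.** *An ergodic $\mu\in\mathcal G_\beta$ is invariant under every $R\in O(N)$ that fixes the vector $\mu(\sigma_0)$.*

*Proof.* These maps are generated by the reflections in hyperplanes $v^\perp$, where $v$ is a unit vector orthogonal to $\mu(\sigma_0)$. Let $R$ be such a reflection, and take $V=\mathbb Rv$. Proposition 6 gives $\tilde\mu+R\tilde\mu=\mu+R\mu$.

By the ergodic theorem, $|\Lambda_L|^{-1}\sum_{x\in\Lambda_L}\sigma_x\cdot v\to0$ almost surely under $\mu$ and under $R\mu$. The same therefore holds under $\tilde\mu$. Taking expectations,
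$$0=\tilde\mu(\sigma_0\cdot v)=\mu\big[a_0\,\omega_a^+(s_0)\big].$$
Since $\omega_a^+(s_0)\ge0$, it vanishes almost surely. By Proposition 6 and Lemma 5(iii), $\omega_{u,t}$ is almost surely flip invariant. That is, $R\mu=\mu$. ∎

**Corollary 8.** *Suppose $k,k'\in\{1,2\}$. If two ergodic measures $\mu,\mu'\in\mathcal G_\beta$ give the same law to $u$, then $\mu'=R\mu$ for some $R\in H:=O(V)\times O(V^\perp)$.*

*Proof.* Let $\Phi(u)$, $F(s)$ and $G(t)$ be bounded and measurable, with $F$ invariant under $O(V)$ and $G$ invariant under $O(V^\perp)$. Apply Proposition 6 first to $V$ and then to $V^\perp$:
$$\mu\big[\Phi(u)F(s)G(t)\big]=\mu\big[\Phi(u)\,\omega_a^+(F)\,G(t)\big]=\mu\big[\Phi(u)\,\omega_a^+(F)\,\omega_b^+(G)\big].$$
Here $\omega_b^+$ is the plus state with $k'$ components. The last expression depends only on the law of $u$.

Averaging an arbitrary product function over $H$ produces a function of the above form. Hence
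$$\int_HR\mu\,dR=\int_HR\mu'\,dR .$$
Both sides are ergodic decompositions. By (G2), the compact orbits $H\mu$ and $H\mu'$ intersect. ∎

## 4. The laws of the angles are totally ordered

We write $\vee$ and $\wedge$ for the coordinatewise maximum and minimum. For a random vector $X$ in $[0,\pi/2]^n$, let $D(X)$ be the relative entropy of its law with respect to $\rho^{\otimes n}$.

**Lemma 9.** *Any two probability measures with bounded densities with respect to $\rho^{\otimes n}$ have a coupling $(U,U')$ such that*
$$D(U\vee U')+D(U\wedge U')\le D(U)+D(U').$$

*Proof.* After an increasing change of variable, we may take $\rho$ to be Lebesgue measure on $[0,1]$.

Let $n=1$. Call the two distribution functions $F_1,F_2$ and their densities $f_1,f_2$. With $\xi$ uniform, put $U=F_1^{-1}(\xi)$ and $U'=F_2^{-1}(\xi)$. Then $U\vee U'$ and $U\wedge U'$ have the absolutely continuous distribution functions $\min(F_1,F_2)$ and $\max(F_1,F_2)$. Since $f_1=f_2$ almost everywhere on $\{F_1=F_2\}$, the two new densities at almost every point are $f_1$ and $f_2$ in some order. So the asserted inequality is an equality.

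For general $n$, use the Knothe–Rosenblatt coupling. Take independent uniform variables $\xi_1,\dots,\xi_n$. Let $U_i$ be the $\xi_i$-quantile of the first measure's conditional law of coordinate $i$, given that the earlier coordinates equal $U_{<i}$. Define $U_i'$ in the same way from the second measure, using the same $\xi_i$.

Put $\mathcal F_i=\sigma(\xi_1,\dots,\xi_i)$. For any adapted vector $X$, the chain rule and convexity of relative entropy give
$$D(X)=\sum_i\mathbb E\,D\big(\mathrm{Law}(X_i\mid X_{<i})\,\big\|\,\rho\big)\le\sum_i\mathbb E\,D\big(\mathrm{Law}(X_i\mid\mathcal F_{i-1})\,\big\|\,\rho\big).$$
Equality holds for $X=U$ and $X=U'$. Apply the inequality to $U\vee U'$ and to $U\wedge U'$, add the results, and use the one-dimensional identity conditionally on each $\mathcal F_{i-1}$. ∎

**Proposition 10.** *Suppose $k,k'\in\{1,2\}$. Let $P,P'$ be the laws of $u$ under $\mu,\mu'\in\mathcal G_\beta$. There is a translation-invariant coupling $Q$ of $P$ and $P'$ under which, almost surely, either $u_x\le u_x'$ for all $x$, or $u_x\ge u'_x$ for all $x$.*

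*Proof.* Let $\Lambda=\Lambda_L$, and let $W$ be the law of $u$ under $\gamma_\Lambda$. By (6), $W$ has density $e^{\Psi}$ with respect to $\rho^{\otimes\Lambda}$, where
$$\Psi(u)=\log Z^k_\Lambda(a)+\log Z_\Lambda^{k'}(b)+\text{const}.$$
Put
$$\Delta(u,u')=\Psi(u\vee u')+\Psi(u\wedge u')-\Psi(u)-\Psi(u').$$

*Step 1: every crossing contributes to $\Delta$.* For a smooth function $f$ on $[0,1]^\Lambda$, the fundamental theorem of calculus gives
$$\begin{aligned}
&f(a\vee a')+f(a\wedge a')-f(a)-f(a')\\
&\qquad=\sum_{x\ne y}(a_x-a_x')_+(a_y'-a_y)_+\int_0^1\!\!\int_0^1\partial_x\partial_yf(a^{\lambda,\lambda'})\,d\lambda\,d\lambda',
\end{aligned}$$
where
$$a^{\lambda,\lambda'}=a\wedge a'+\lambda(a-a')_++\lambda'(a'-a)_+\ \ge\ a\wedge a'.$$
Sine is increasing and cosine is decreasing on $[0,\pi/2]$. So the pair $(u\vee u',u\wedge u')$ corresponds to $(a\vee a',a\wedge a')$ and to $(b\wedge b',b\vee b')$.

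Apply the formula to both logarithms in $\Psi$. By Lemma 4, every resulting term is nonnegative. Fix $z\ne0$, and keep only the terms from $\log Z^k_\Lambda$ with $y=x+z$ and $x+C_z\subset\Lambda$. This gives
$$\Delta(u,u')\ge\kappa_z\sum_{x:\ x+C_z\subset\Lambda}g_z(T_xu,T_xu'),\tag{8}$$
where
$$g_z(u,u')=(a_0-a_0')_+\,(a_z'-a_z)_+\prod_{w\in C_z}(a_w\wedge a_w')^2 .$$
The function $g_z$ is continuous and local, with values in $[0,1]$.

*Step 2: the mean of $\Delta$ is of boundary order.* Couple $P_\Lambda$ and $P'_\Lambda$ by Lemma 9, and call the result $(U,U')$. This coupling does not depend on $z$. For any $X$ we have $D(\mathrm{Law}(X)\|W)=D(X)-\mathbb E\Psi(X)$. Therefore
$$\begin{aligned}
0&\le D\big(\mathrm{Law}(U\vee U')\,\|\,W\big)+D\big(\mathrm{Law}(U\wedge U')\,\|\,W\big)\\
&\le D(P_\Lambda\|W)+D(P'_\Lambda\|W)-\mathbb E\Delta(U,U').
\end{aligned}$$
By (1), each of the last two relative entropies is at most $2\beta|\partial\Lambda|$. Hence
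$$\mathbb E\Delta(U,U')\le4\beta|\partial\Lambda|.\tag{9}$$

*Step 3: the infinite-volume coupling.* Extend $U$ and $U'$ by zero outside $\Lambda_L$. Let $Q_L$ be the law of $(T_YU,T_YU')$, where $Y$ is independent and uniform in $\Lambda_L$. By compactness, $(Q_L)$ has a weak limit point $Q$.

The distance from $Y$ to the complement of $\Lambda_L$ tends to infinity in probability. So $Q$ is translation invariant, and its marginals are $P$ and $P'$. By (8) and (9),
$$Q_L(g_z)\le\frac{4\beta|\partial\Lambda_L|}{\kappa_z|\Lambda_L|}+\mathbb P(Y+C_z\not\subset\Lambda_L)\longrightarrow0 .$$
Thus $Q(g_z)=0$ for every $z\ne0$. All $a_w$ and $a'_w$ are almost surely positive, so
$$Q(u_0>u_0',\ u_z<u_z')=0 .$$
By translation invariance and a countable union, almost surely there is no pair $x,y$ with $u_x>u_x'$ and $u_y<u'_y$. ∎

**Corollary 11.** *In Proposition 10, suppose that $\mu$ and $\mu'$ are ergodic and that $\mu(a_0^2)=\mu'(a_0^2)$. Then $P=P'$.*

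*Proof.* Under $Q$, the differences $a_x^2-(a_x')^2$ are almost surely all nonnegative or all nonpositive. With translation invariance, this gives for every $L$
$$Q\big[\,|a_0^2-(a_0')^2|\,\big]=Q\bigg[\,\Big|\frac1{|\Lambda_L|}\sum_{x\in\Lambda_L}a_x^2-\frac1{|\Lambda_L|}\sum_{x\in\Lambda_L}(a_x')^2\Big|\,\bigg].$$
By the ergodic theorem for each marginal, the two averages converge in $L^1$ to the same constant. The left side is therefore zero, and $u=u'$ almost surely. ∎

## 5. Proof of Theorem 1

Fix $V$ with $(k,k')=(1,1)$, $(1,2)$ or $(2,2)$, according as $N=2$, $3$ or $4$. Let $\pi_V$ be the orthogonal projection onto $V$.

For $\mu\in\mathcal G_\beta$, the function
$$R\longmapsto(R\mu)(a_0^2)=\mu\big(|\pi_VR\sigma_0|^2\big)$$
is continuous on the connected group $SO(N)$, and its Haar average is $k/N$. It therefore takes the value $k/N$.

Given two ergodic elements of $\mathcal G_\beta$, rotate each so that $a_0^2$ has mean $k/N$. By Corollary 11, the rotated measures give the same law to $u$. By Corollary 8, they differ by an element of $O(N)$. Hence **the ergodic elements of $\mathcal G_\beta$ form a single $O(N)$-orbit.**

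In particular, $|\mu(\sigma_0)|$ is the same for all ergodic $\mu\in\mathcal G_\beta$. By (G2) and (G4), it equals $m^*(\beta)$. So for each $v$ there is an ergodic element $\mu_\beta^v$ with mean spin $m^*(\beta)v$. Two such elements differ by an orthogonal map fixing $m^*(\beta)v$, so they coincide by Corollary 7. It follows that $R\mu_\beta^v=\mu_\beta^{Rv}$, and (G2) gives assertion 2.

It remains to prove the uniqueness in assertion 1 among all of $\mathcal G_\beta$. If $m^*(\beta)=0$, all the $\mu_\beta^v$ coincide, and there is nothing to prove. If $m^*(\beta)>0$, a mixture $\int\mu_\beta^w\,\pi(dw)$ has mean spin $m^*(\beta)v$ only if $\int w\,\pi(dw)=v$. Since $v$ and $w$ are unit vectors, this forces $\pi=\delta_v$.

Finally, $\frac12\sum_yJ_{0y}\,\mu(\sigma_0\cdot\sigma_y)$ is affine in $\mu$ and invariant under $O(N)$, so it is constant on $\mathcal G_\beta$. By (G4), the convex function $p(\cdot,0)$ is differentiable on $(0,\infty)$. It is therefore continuously differentiable. ∎

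## 6. Proofs of Theorems 2 and 3

By Theorem 1, the only $O(N)$-invariant element of $\mathcal G_\beta$ is the uniform mixture
$$\bar\mu_\beta=\int_{\mathbb S^{N-1}}\mu_\beta^v\,dv .$$
Compactness and (G1) then show that
$$\langle\cdot\rangle_{L,\beta}\to\bar\mu_\beta\ \text{ weakly},\qquad\text{and}\qquad\beta\mapsto\bar\mu_\beta\ \text{ is weakly continuous.}\tag{10}$$

### Proof of Theorem 2

For integers $r\ge0$, put
$$B_r=\Big|\frac1{|\Lambda_r|}\sum_{x\in\Lambda_r}\sigma_x\Big|^2,\qquad f_r(q)=\frac1{|\Lambda_r|}\sum_{x\in\Lambda_r}e^{iq\cdot x}.$$
Summing the geometric series in each coordinate gives
$$|f_r(q)|\le\min\Big\{1,\frac{\pi\sqrt d}{(2r+1)|q|}\Big\}.$$
Fourier inversion on the torus gives
$$\langle B_r\rangle_{L,\beta}-\langle|M_L|^2\rangle_{L,\beta}=L^{-d}\sum_{q\ne0}|f_r(q)|^2\,\widehat G_L(q).$$
Fix $0<\eta<\min(2,d-\alpha)$. The sums $L^{-d}\sum_{q\ne0}|q|^{-\alpha-\eta}$ are bounded uniformly in $L$. Since $\widehat G_L\ge0$, (IR) gives, for even $L$,
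$$0\le\langle B_r\rangle_{L,\beta}-\langle|M_L|^2\rangle_{L,\beta}\le\frac{C'}{\beta(2r+1)^\eta},$$
with $C'$ independent of $L$, $r$ and $\beta$.

By Theorem 1 and the ergodic theorem, $\bar\mu_\beta(B_r)\to m^*(\beta)^2$ as $r\to\infty$. Letting first $L\to\infty$, using (10), and then $r\to\infty$, we obtain
$$\lim_{L\to\infty,\ L\text{ even}}\langle|M_L|^2\rangle_{L,\beta}=m^*(\beta)^2.\tag{11}$$
Consequently, for every $r$,
$$0\le\bar\mu_\beta(B_r)-m^*(\beta)^2\le\frac{C'}{\beta(2r+1)^\eta}.\tag{12}$$

Each function $\beta\mapsto\bar\mu_\beta(B_r)$ is continuous by (10). By (12), these functions converge locally uniformly on $(0,\infty)$ to $(m^*)^2$. So $m^*$ is continuous.

By (G1), $m^*=0$ for small $\beta$. The case $r=0$ of (12) gives $m^*(\beta)^2\ge1-C'/\beta$. Hence $0<\beta_c<\infty$. Continuity gives $m^*(\beta_c)=0$, and Theorem 1 gives uniqueness at $\beta_c$.

For the two-point function, write
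$$\langle\sigma_0\cdot\sigma_x\rangle_{L,\beta}=\langle|M_L|^2\rangle_{L,\beta}+\int e^{-iq\cdot x}\,\pi_L(dq),\qquad\pi_L=L^{-d}\sum_{q\ne0}\widehat G_L(q)\,\delta_q .$$
By (IR) and $\alpha<d$, any weak limit point of $\pi_L$ along even $L$ has an integrable density, bounded by a multiple of $|q|^{-\alpha}$. Now (10), (11) and the Riemann–Lebesgue lemma give
$$\bar\mu_\beta(\sigma_0\cdot\sigma_x)\to m^*(\beta)^2\qquad\text{as }|x|\to\infty.$$
At $\beta_c$ the limit is zero. ∎

### Proof of Theorem 3

The random measure $\mathcal E_L$ takes values in the compact space of translation-invariant probability measures. Its mean is $\langle\cdot\rangle_{L,\beta}$, and $\mathcal E_L(\sigma_0)=M_L$. Let $\mathcal E$ be a subsequential limit in law along even $L$.

By (10), the mean of $\mathcal E$ is $\bar\mu_\beta$. By uniqueness of the ergodic decomposition, $\mathcal E$ is almost surely a mixture of the $\mu_\beta^v$. If $m^*(\beta)=0$, this finishes the proof.

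Suppose $m^*(\beta)>0$. Then $|\mathcal E(\sigma_0)|\le m^*(\beta)$, with equality only when the mixture is concentrated on a single $v$. By (11),
$$\mathbb E|\mathcal E(\sigma_0)|^2=m^*(\beta)^2,$$
so equality holds almost surely. Thus $\mathcal E=\mu_\beta^\Theta$ with $\Theta=\mathcal E(\sigma_0)/m^*(\beta)$. Rotation invariance makes $\Theta$ uniform. All subsequential limits therefore have the asserted law. ∎
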